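\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pp}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\HH}{\mathsf H}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Interior bubbling with any number of peaks]{Interior bubbling with any number of peaks for the critical Lin--Ni--Takagi problem in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of $\Delta u-\la u+u^5=0$ with zero Neumann data in a smooth bounded domain $\Omega\subset\R^3$. Del Pino, Musso, Rom\'an and Wei found a number $\la_*$ at which a solution with one interior bubble appears. We show that, in every domain, $\la_*$ is the first term of an increasing sequence $\la_k^*\sim c_*(k/|\Omega|)^{2/3}$ such that solutions with $k$ interior bubbles exist as $\la\downarrow\la_k^*$, and at no smaller value. All interior blow-up takes place at critical points of one analytic function built from Green's function, from above and at an explicit rate. For generic domains, but not for all, every critical point occurs. When the boundary has positive mean curvature we compute the Leray--Schauder degree of all solutions for every $\la$. We also prove that the Lin--Ni conjecture holds in a three-dimensional domain if and only if the domain is mean convex.
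\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\Omega$ is a smooth, bounded, connected open subset of $\R^3$, and $\HH$ is the mean curvature of $\pp\Omega$, equal to $1$ for the unit ball. For $\la>0$ we study
\begin{equation}\label{P}
\Delta u-\la u+u^5=0,\quad u>0\quad\text{in }\Omega,\qquad \pp_\nu u=0\quad\text{on }\pp\Omega .
\end{equation}
This is the critical case of the problem of Lin, Ni and Takagi \cite{LNT}. Compactness can be lost through the \emph{bubbles}
\[
w_{\zeta,\mu}(x)=3^{1/4}\Big(\frac{\mu}{\mu^2+|x-\zeta|^2}\Big)^{1/2},
\]
which are all the positive solutions of $\Delta w+w^5=0$ in $\R^3$ \cite{CGS}.

Much of the literature concerns extreme values of $\la$. For large $\la$, least energy solutions concentrate on the boundary \cite{NPT}. For small $\la$, Lin and Ni \cite{LN} conjectured that the constant $\la^{1/4}$ is the only solution. This was proved for convex domains by Zhu \cite{Z} and Wei and Xu \cite{WX}. Druet, Robert and Wei \cite{DRW} proved it for $\HH>0$ among solutions with a prescribed energy bound. Wang, Wei and Yan \cite{WWY} disproved it in certain symmetric domains with $\HH<0$ somewhere.

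Interior bubbling occurs at intermediate values of $\la$. Let $G_\la$ be the Neumann Green function of $-\Delta+\la$, let $\Gamma(x)=1/(4\pi|x|)$, and let
\[
g_\la(x)=\lim_{y\to x}\big[\Gamma(x-y)-G_\la(x,y)\big].
\]
The role of the sign of $g_\la$ was seen by Rey and Wei \cite{RW} for nearly critical exponents. Del Pino, Musso, Rom\'an and Wei \cite{DMRW} proved that \eqref{P} has a solution with one interior bubble as $\la\downarrow\la_*$, where $\la_*$ is determined by $\max_\Omega g_{\la_*}=0$. Salazar \cite{Sa} later obtained sign-changing bubbling solutions near special values of $\la$, for instance with two bubbles in thin annuli. Our first result gives any number of positive bubbles in any domain, together with the optimal thresholds. Let $\tau>0$ solve $\tau\tanh\tau=1$, so that $\tau^2\approx1.43923$.

\begin{theorem}\label{t1}
There are numbers $\la_*=\la_1^*<\la_2^*<\cdots$ with the following properties.

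\noindent{\rm(i)} For each $k\ge1$ and all $\la>\la_k^*$ close to $\la_k^*$, Problem \eqref{P} has a solution
\[
u_\la=\sum_{i=1}^k w_{\zeta_i,\mu_i}+O\big((\la-\la_k^*)^{1/2}\big)\quad\text{uniformly in }\Omega .
\]
Each $\mu_i$ is comparable to $\la-\la_k^*$, and the points $\zeta_i$ stay away from each other and from $\pp\Omega$.

\noindent{\rm(ii)} Let $u_n$ be solutions for $\la_n\to\la_0<\infty$ that are uniformly bounded on $\pp\Omega$ but have $\max u_n\to\infty$. Then, along a subsequence, $u_n$ has a fixed finite number $k$ of bubbles and $\la_n>\la_0\ge\la_k^*$.

\noindent{\rm(iii)} We have $\la_k^*\ge\tau^2\big(4\pi k/(3|\Omega|)\big)^{2/3}$, with equality if $k=1$ and $\Omega$ is a ball. As $k\to\infty$, $\la_k^*(|\Omega|/k)^{2/3}$ tends to a constant $c_*\in(0,\infty)$ independent of $\Omega$.
\end{theorem}

To describe these numbers, let $\Omega_k^*$ be the set of $k$-tuples $\zeta=(\zeta_1,\dots,\zeta_k)$ of distinct points of $\Omega$. Let $M_\la(\zeta)$ be the symmetric matrix with entries
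\[
M_{ii}=g_\la(\zeta_i),\qquad M_{ij}=-G_\la(\zeta_i,\zeta_j)\quad(i\ne j).
\]
We shall see that its lowest eigenvalue $\rho_\la(\zeta)$ vanishes for exactly one value $\la=\La(\zeta)$. Then
\[
\la_k^*=\min_{\Omega_k^*}\La .
\]
The set $\Sigma$ of all critical values of $\La$, for all $k$, has finitely many points in each bounded interval. When $\HH>0$, the function $\La$ controls the whole solution set.

\begin{theorem}\label{t2}
Assume $\HH>0$ on $\pp\Omega$. The solutions of \eqref{P} are uniformly bounded for $\la\in[a,b]$ whenever $[a,b)\cap\Sigma=\emptyset$, and in particular for each fixed $\la$. For every $\la>0$, their total Leray--Schauder degree as zeros of $u\mapsto u-(-\Delta+\la)^{-1}u_+^5$ in $C^1(\bar\Omega)$ is
\[
d(\la)=-1-\sum_{k\ge1}\frac1{k!}\,\chi\big(\{\zeta\in\Omega_k^*:\ M_\la(\zeta)\text{ is positive definite}\}\big).
\]
Here $\chi$ is the Euler characteristic, and the sum is finite.
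\end{theorem}

The same analysis, with one further construction, decides the Lin--Ni conjecture in dimension three. No bound on the energy is assumed.

\begin{theorem}\label{t3}
The constant is the only solution of \eqref{P} for all small $\la$ if and only if $\HH\ge0$ on $\pp\Omega$. If $\HH<0$ somewhere, there is a nonconstant solution for every small $\la$.
\end{theorem}

The closest results concern the three-dimensional Brezis--Nirenberg problem. There the matrix $M_\la$, which goes back to Bahri, Li and Rey \cite{BLR}, was used by Musso and Salazar \cite{MS} to construct $k$-bubble solutions. They assume that a nondegenerate critical configuration exists, and they give examples in thin annuli. K\"onig and Laurain \cite{KL} obtained necessary conditions and exact rates for that problem. We borrow from them the idea of using analyticity in place of nondegeneracy. On the round sphere, Hebey and Wei \cite{HW} found a sequence of $k$-bubble resonances for a related system by using symmetry. Degree counts across blow-up values go back to Li \cite{Li} and Chen and Lin \cite{CL} for other equations.

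Theorem \ref{t1} follows from a general result, Theorem \ref{t4}, stated in \S2. Sections 3--6 carry out a finite-dimensional reduction, and \S7 shows that the reduction captures all interior blow-up. The existence, classification and degree statements are proved in \S8. Generic and exceptional domains are treated in \S9, and Theorem \ref{t3} in \S10.

\section{Properties of $\La$ and statement of the main result}

Write $Y(x)=\exp(-\sqrt\la|x|)\Gamma(x)$ and $G_\la(x,y)=Y(x-y)+R_\la(x,y)$, so that
\[
g_\la(x)=\frac{\sqrt\la}{4\pi}-R_\la(x,x).
\]
The function $R_\la$ is symmetric, solves $\Delta R=\la R$ in each variable, and is holomorphic in $\operatorname{Re}\la>0$. It thus solves the elliptic equation $(\Delta_x+\Delta_y+\Delta_\la-2\la)R=0$ and is jointly real analytic. The off-diagonal entries of $M_\la$ are negative. By the Perron--Frobenius theorem, $\rho_\la$ is simple and has a unit eigenvector $e=e_\la(\zeta)$ with positive entries. Both are analytic. For $m\in\R^k$ put $\mathcal G_m=\sum m_iG_\la(\cdot,\zeta_i)$. The resolvent identity gives
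\begin{equation}\label{b}
b:=\pp_\la\rho_\la(\zeta)=\int_\Omega\mathcal G_e^2>0 .
\end{equation}

We use a variational description of $M_\la$, familiar from the theory of point interactions \cite{AGHH}. For any open set $D$ containing the $\zeta_i$, the weak Neumann problem in $H^1(D)$ defines a Green function and a matrix $M_\la^D$. Consider functions $v$ that are $H^1$ in $D$ away from the $\zeta_i$, and such that $v-m_i\Gamma(\cdot-\zeta_i)$ is Lipschitz near $\zeta_i$, with value $\gamma_i$ there. Set
\[
Q_D(v)=\lim_{r\to0}\Big[\int_{D\setminus\bigcup B_r(\zeta_i)}(|\nabla v|^2+\la v^2)-\frac{|m|^2}{4\pi r}\Big]-2m\cdot\gamma .
\]

\begin{lemma}\label{var}
For fixed $m$ we have $m\cdot M_\la^Dm=\min Q_D$, attained at $\mathcal G_m$. If $D_j\subset D$ are disjoint open sets which together contain the $\zeta_i$, and $m^j$ is the part of $m$ belonging to $D_j$, then
\begin{equation}\label{super}
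m\cdot M_\la^Dm\ge\sum_j m^j\cdot M_\la^{D_j}m^j .
\end{equation}
\end{lemma}

\begin{proof}
For $\mathcal G_m$ we have $\gamma=-M^D_\la m$, and integration by parts shows that the limit equals $m\cdot\gamma$. Thus $Q_D(\mathcal G_m)=m\cdot M_\la^Dm$. In $Q_D(\mathcal G_m+\varphi)$, the cross term $2\sum m_i\varphi(\zeta_i)$ cancels the change in $-2m\cdot\gamma$. Hence
\[
Q_D(\mathcal G_m+\varphi)=Q_D(\mathcal G_m)+\int_D(|\nabla\varphi|^2+\la\varphi^2).
\]
Finally, $Q_D(\mathcal G_m)\ge\sum_jQ_{D_j}(\mathcal G_m)$, which gives \eqref{super}.
\end{proof}

\begin{lemma}\label{Lam}
The function $\La:\Omega_k^*\to(0,\infty)$ is well defined and real analytic, and its sublevel sets $\{\La\le t\}$ are compact. Moreover $\la_k^*<\la_{k+1}^*$, and Theorem \ref{t1}{\rm(iii)} holds.
\end{lemma}

\begin{proof}
We first bound $k$, in the manner of Weinberger \cite{W}. Let $\ell=\tau/\sqrt\la$. Put $\psi(r)=\cosh(\sqrt\la r)/(4\pi r)$ for $r\le\ell$ and $\psi(r)=\psi(\ell)$ for $r\ge \ell$. Then $\psi'<0$ on $(0,\ell)$ and $\psi'(\ell)=0$. So $\psi$ is the Neumann Green function of $B_\ell$ with pole $0$, and $Q_{B_\ell}(\psi)=g^{B_\ell}_\la(0)=0$.

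The function $J=\psi'^2+\la\psi^2$ is nonincreasing, since $J'=4\psi'(\la\psi-\psi'/r)$ on $(0,\ell)$. With $r(x)=\min_i|x-\zeta_i|$ we have
\[
J(r(x))-J(\ell)\le\sum_i\big[J(|x-\zeta_i|)-J(\ell)\big],
\]
and all terms are nonnegative. Thus $v=\psi(r(x))$, for which $m=(1,\dots,1)$, satisfies $Q_D(v)\le J(\ell)(|D|-k|B_\ell|)$. For bounded $D$ we conclude that
\begin{equation}\label{vol}
M_\la^D(\zeta)\ge0\quad\Longrightarrow\quad k\le\frac{3|D|\la^{3/2}}{4\pi\tau^3}.
\end{equation}
In particular $\rho_\la(\zeta)<0$ for small $\la$. For large $\la$ the balls $B_\ell(\zeta_i)$ are disjoint and lie in $\Omega$, so $\rho_\la(\zeta)\ge0$ by \eqref{super}. By \eqref{b}, $\La$ is well defined and analytic. The lower bound for $\la_k^*$ is \eqref{vol}, and the centre of a ball gives equality.

Testing with $v=Y(\cdot-x)$ gives
\begin{equation}\label{gup}
g_\la(x)\le\frac{\sqrt\la}{4\pi}-\int_{\R^3\setminus\Omega}|\nabla Y(y-x)|^2\,dy ,
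\end{equation}
which tends to $-\infty$ as $x\to\pp\Omega$. If $M_\la(\zeta)\ge0$, then $g_\la(\zeta_i)\ge0$, and $G_\la(\zeta_i,\zeta_j)\le\sqrt\la/4\pi$ by the $2\times2$ minors. So the points stay away from $\pp\Omega$ and from each other. This proves compactness. At $\la=\La(\zeta)$ the kernel of $M_\la(\zeta)\ge0$ is spanned by a positive vector, so the proper principal submatrices are positive definite. Deleting a point therefore strictly lowers $\La$, and $\la_k^*<\la_{k+1}^*$.

Let $N(\la,D)$ be the largest $k\ge0$ such that $M_\la^D(\zeta)\ge0$ for some $k$ distinct points of $D$. It is superadditive in $D$ by \eqref{super}, and $N(\la,tD)=N(t^2\la,D)$. Hence $n(t)=N(1,(0,t)^3)$ satisfies $n(s)\ge\lfloor s/t\rfloor^3n(t)$, and $n(t)/t^3\to\beta:=\sup_t n(t)/t^3$. Here $\beta<\infty$ by \eqref{vol}, and $\beta>0$ because a large cube contains a ball of radius $\tau$. Filling a bounded open set $D$ with cubes gives
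\[
\liminf_{\la\to\infty}\la^{-3/2}N(\la,D)\ge\beta|D| .
\]
Apply this to $\Omega$ and to $C\setminus\bar\Omega$, where $C\supset\bar\Omega$ is a cube. Superadditivity then gives $N(\la,\Omega)\sim\beta|\Omega|\la^{3/2}$. Since $N(\la_k^*,\Omega)=k$, the limit in (iii) is $c_*=\beta^{-2/3}$.
\end{proof}

By \L ojasiewicz's inequality \cite{Lo} and compactness, for each $\la_0$ there are $\theta\in(0,1)$ and $c>0$ such that
\begin{equation}\label{Loj}
|\nabla\La|\ge c|\La-\la_0|^\theta\quad\text{in a neighbourhood of }\{\La=\la_0\}.
\end{equation}
So the critical values are isolated for each $k$, and $\Sigma$ is locally finite because $\la_k^*\to\infty$. It also follows \cite{Lo} that, for small $\delta$, motion along gradient lines defines a continuous retraction $\Pi$ of the strip
\[
S_\delta=\{|\La-\la_0|\le\delta/2\}
\]
onto $\{\La=\la_0\}$. It moves points by $O(\delta^{1-\theta})$.

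Let $K$ be an open and closed subset of the set of critical points at level $\la_0$. Take a compact neighbourhood $K'$ of $K$ in $\{\La=\la_0\}$ containing no other critical point, and put
\[
P_\delta=\Pi^{-1}(K'),\qquad P_\delta^-=P_\delta\cap\{\La=\la_0-\delta/2\}.
\]
The group $H_*(P_\delta,P_\delta^-;\mathbb Z_2)$ is the homology Conley index of $K$ for the flow of $-\nabla\La$. It does not depend on the choices made \cite{C}. We call $K$ \emph{essential} if this group is nonzero. A nondegenerate critical point is essential. So is any nonempty $K$ consisting of local minima, since then we may take $K'=K$ and $P_\delta^-=\emptyset$.

\begin{theorem}\label{t4}
{\rm(a)} Let $u_n$ solve \eqref{P} for $\la_n\to\la_0\in[0,\infty)$. Assume that $\max u_n\to\infty$ and that $u_n$ is uniformly bounded on $\pp\Omega$. Then there are $k\ge1$ and $\zeta^0\in\Omega_k^*$ with
\[
\La(\zeta^0)=\la_0,\qquad\nabla\La(\zeta^0)=0,
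\]
such that, along a subsequence, $\la_n>\la_0$ and, uniformly in $\Omega$,
\begin{equation}\label{form}
u_n=\sum_{i=1}^kw_{\zeta_{i,n},\mu_{i,n}}+O\big((\la_n-\la_0)^{1/2}\big),\qquad
\frac{\mu_{i,n}}{\la_n-\la_0}\to\frac{4b\,e_i^2}{\la_0\sum_je_j^4}.
\end{equation}
Here $\zeta_n\to\zeta^0$, and $b$, $e$ are evaluated at $(\la_0,\zeta^0)$. We call such a $\zeta^0$ a \emph{bubbling configuration}.

\noindent{\rm(b)} Let $K$ be an essential critical set at level $\la_0$. For all $\la>\la_0$ close to $\la_0$ there is a solution of the form \eqref{form}, with centres $\zeta_\la$ satisfying $\dist(\zeta_\la,K)\to0$ as $\la\downarrow\la_0$.

\noindent{\rm(c)} For $X$ in a residual subset of a neighbourhood of $0$ in $C^\infty(\bar\Omega;\R^3)$, all critical points of $\La$ for the domain $(\mathrm{id}+X)\Omega$ are nondegenerate, for all $k$. In such a domain the bubbling configurations are exactly the critical points of $\La$.

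\noindent{\rm(d)} There is a smooth bounded domain in which some critical point of $\La$ is not a bubbling configuration.
\end{theorem}

Theorem \ref{t1} follows from Lemma \ref{Lam}, part (a), and part (b) with $K$ the set of minimizers of $\La$. For $k=1$, part (b) contains both cases of \cite[Theorem 2]{DMRW}. Part (d) shows that its hypothesis cannot be dropped. We do not give a criterion deciding which inessential critical sets produce solutions.

\section{Energy expansion}

We work in $H^1(\Omega)$ with the norm $\|u\|^2=\int_\Omega(|\nabla u|^2+\la u^2)$. The solutions of \eqref{P} are the nonzero critical points of
\[
E(u)=\frac12\|u\|^2-\frac16\int_\Omega u_+^6 .
\]
We regard $E'(u)$ as a vector and $E''(u)$ as a self-adjoint operator.

Fix $k$, a compact interval of positive $\la$'s, a compact permutation-invariant subset of $\Omega_k^*$, and $A>0$. A parameter $p=(m,\zeta)$ is \emph{admissible} if $\zeta$ lies in that subset, $m_i\ge|m|/A$ for all $i$, and $|m|>0$ is small. Estimates are uniform in admissible $p$. We put
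\[
\mu_i=m_i^2,\qquad \mu=|m|^2,\qquad w_i=w_{\zeta_i,\mu_i},\qquad \ve=|m|\,|Mm|+|m|^4\le C\mu,
\]
where $M=M_\la(\zeta)$. We also put $\alpha=4\pi3^{1/4}$, so that $\int_{\R^3}w_i^5=\alpha m_i$.

Choose $r_0$ so that the balls $B_{3r_0}(\zeta_i)$ are disjoint and lie in $\Omega$, and let $B_i=B_{r_0}(\zeta_i)$. Let $f_i$ be $w_i^5$ times a fixed radial cut-off, equal to $1$ on $B_i$ and supported in $B_{2r_0}(\zeta_i)$. Our approximate solution is
\[
U=\sum_iU_i,\qquad U_i(x)=\int_\Omega G_\la(x,y)f_i(y)\,dy .
\]
Let $D_a$ be one of the \emph{dilations} $\mu_i\pp_{\mu_i}$ or \emph{translations} $\mu_i\pp_{\zeta_{il}}$, and put $Z_a=D_aU$ and $z_a=D_aw_i$. Both $D_af_i$ and $D_aD_{a'}f_i$ are $O(w_i^5)$. Hence $Z_a$ and $D_aZ_{a'}$ are bounded in $H^1$. The model energy is
\[
F_0(p)=\frac{\alpha^2}2\Big(m\cdot Mm-\frac\la8\sum_im_i^4\Big).
\]

\begin{lemma}\label{exp}
We have $\|E'(U)\|\le C\ve$ and $U=\sum w_i+O(|m|)$. For a dilation,
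\[
\langle E'(U),Z_a\rangle=D_aF_0+O(|m|\ve),\qquad\|E''(U)Z_a\|\le C\mu .
\]
For a translation, provided that $|Mm|=O(|m|^3)$,
\[
\langle E'(U),Z_a\rangle=D_aF_0+O(\mu^{7/2}),\qquad\|E''(U)Z_a\|\le C\mu^2 .
\]
\end{lemma}

\begin{proof}
Let $r=|x-\zeta_i|$. The mean value formula for $\Delta-\la$ gives
\[
U_i=w_i+\omega_i+q_iR_\la(\cdot,\zeta_i)\ \text{ in }\Omega,\qquad U_i=q_iG_\la(\cdot,\zeta_i)\ \text{ for }r\ge2r_0,
\]
where
\begin{gather*}
q_i=\int f_i\,\frac{\sinh(\sqrt\la r)}{\sqrt\la r}=\alpha m_i+O(\mu^{5/2}|\log\mu|),\\
\omega_i=(Y-\Gamma)*f_i-\Gamma*(w_i^5-f_i).
\end{gather*}
The function $\omega_i$ is radial about $\zeta_i$. The kernel $Y-\Gamma$ is bounded and Lipschitz, and equals $-\frac{\sqrt\la}{4\pi}+\frac\la{8\pi}|x|+O(|x|^2)$. Hence $\omega_i$, $\nabla\omega_i$, $\mu_i\pp_{\mu_i}\omega_i$ and $\mu_i\pp_{\mu_i}q_i$ are $O(\mu^{1/2})$. This gives $U=\sum w_i+O(|m|)$.

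In $B_i$ we have
\[
\psi_i:=U-w_i=\omega_i+h_i,\qquad h_i=q_iR_\la(\cdot,\zeta_i)+\sum_{j\ne i}q_jG_\la(\cdot,\zeta_j),
\]
and $h_i=O(\mu^{1/2})$ in $C^3$. With $\Theta_i=|\cdot|*w_i^5$ we obtain
\begin{equation}\label{psi}
\psi_i=-\alpha(Mm)_i+\frac\la{8\pi}\Theta_i+\nabla h_i(\zeta_i)\cdot(x-\zeta_i)+O(\mu^{1/2}r^2+\mu^{5/2}|\log\mu|).
\end{equation}
Solving $\Delta\Theta_i=8\pi w_i$, with $\Theta_i(\zeta_i)=2\alpha m_i^3$, gives
\[
\Theta_i=\alpha m_i^3\Big(\sqrt{1+t^2}+\frac{\operatorname{arsinh}t}t\Big),\quad t=\frac r{\mu_i},\qquad\text{and so}\qquad \int_{\R^3}w_i^5\Theta_i=\pi\alpha^2\mu_i^2 .
\]
In particular, in $B_i$,
\begin{equation}\label{psib}
|\psi_i|\le C\big(|Mm|+\mu^{1/2}(\mu+r)\big)\le C\mu^{1/2}\le Cw_i .
\end{equation}

Now $\langle E'(U),v\rangle=-\int\mathcal Ev$, where $\mathcal E=U^5-\sum f_j$. We have $\mathcal E=5w_i^4\psi_i+O(w_i^3\psi_i^2)$ in $B_i$, and $\mathcal E=O(\mu^{5/2})$ outside these balls. Since
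\[
\|w_i^4\|_{L^{6/5}}\le C\mu^{1/2},\qquad\|(\mu+r)w_i^4\|_{L^{6/5}}\le C\mu^{3/2},
\]
we get $\|\mathcal E\|_{L^{6/5}}\le C\ve$.

Put $\kappa=\mu^{1/2}$ for a dilation and $\kappa=\mu^{3/2}$ for a translation. The formula for $U_i$ gives $|Z_a-z_a1_{B_i}|\le C\kappa$. Also $|z_a|\le Cw_i$ for a dilation, and $|z_a|\le C\mu w_i/(\mu+r)$ for a translation. Under the stated assumptions, \eqref{psib} then gives $|\psi_iz_a|\le C\kappa w_i$. Therefore
\[
|D_af_i-5U^4Z_a|\le C\kappa\sum_jw_j^4,\qquad\text{so that}\qquad \|E''(U)Z_a\|\le C\kappa\mu^{1/2}.
\]
Moreover
\[
\langle E'(U),Z_a\rangle=-\int_{B_i}D_a(w_i^5)\,\psi_i+O\Big(\int_{B_i}w_i^3|z_a|\psi_i^2+\kappa\ve\Big).
\]

For a dilation the remainder is $O(\mu|Mm|^2+\mu^3+|m|\ve)=O(|m|\ve)$. Insert \eqref{psi} into the main term. The linear term drops out by parity. By symmetry of the convolution, $\int D_a(w_i^5)\Theta_i=\frac12D_a\int w_i^5\Theta_i$. So the main term is
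\[
\frac{\alpha^2}2m_i(Mm)_i-\frac{\alpha^2\la}8m_i^4+O(\mu^3|\log\mu|)=D_aF_0+O(|m|\ve).
\]

For a translation the remainder is $O(\mu^4|\log\mu|+\mu^{7/2})$. Now $D_a(w_i^5)=-\mu_i\pp_l(w_i^5)$ is odd about $\zeta_i$. Thus $\omega_i$ and the Taylor terms of $h_i$ of orders $0$ and $2$ drop out. The main term is $-\mu_i\alpha m_i\pp_lh_i(\zeta_i)+O(\mu^4|\log\mu|)$. By the symmetry of $R_\la$ and $G_\la$, this is $D_aF_0+O(\mu^4|\log\mu|)$.
\end{proof}

\section{Critical multi-bubbling}

In this section $F=F_\la(m,\zeta)$ is any $C^2$ function of the admissible parameters such that, with $m^3=(m_1^3,\dots,m_k^3)$,
\begin{align}
\nabla_mF&=\alpha^2\Big(Mm-\frac\la4m^3\Big)+O(\ve),\label{Fm}\\
\nabla_\zeta F&=\frac{\alpha^2}2\nabla_\zeta(m\cdot Mm)+O(|m|^5)\qquad\text{when }|Mm|=O(|m|^3).\label{Fz}
\end{align}
By \eqref{b}, $\rho_\la(\zeta)=\hat b\,(\la-\La(\zeta))$, where $\hat b(\la,\zeta)$ is smooth and positive and equals $b$ at $\la=\La(\zeta)$. Hence
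\begin{equation}\label{grho}
\nabla_\zeta\rho_\la=-\hat b\,\nabla\La+O(|\la-\La|).
\end{equation}
Let $V=\{y\in\R^k:\sum y_i=0\}$. It is a complement of every positive vector.

\begin{lemma}\label{nec}
Let $(m_n,\zeta_n)$ be critical points of $F_{\la_n}$, with $m_n\to0$, $\zeta_n\to\zeta^0$ and $\la_n\to\la_0$. Then $\La(\zeta^0)=\la_0$, $\nabla\La(\zeta^0)=0$, and $\la_n>\la_0$ for large $n$. The numbers $\mu_{i,n}=m_{i,n}^2$ satisfy the limit in \eqref{form}. Moreover $\La(\zeta_n)-\la_0=o(\la_n-\la_0)$, and $m_n=se+y$ with $y\in V$ and $y=O(s^3)$.
\end{lemma}

\begin{proof}
We omit $n$. From \eqref{Fm} we get $|Mm|=O(|m|^3)$. So any limit of $m/|m|$ is a positive null vector of $M_{\la_0}(\zeta^0)$. It must be $e$, and hence $\La(\zeta^0)=\la_0$.

Write $m=se+y$ with $y\in V$. Since $\rho\,e\cdot m=e\cdot Mm$, we have $\rho=O(s^2)$. Then $My=O(s^3)$, and $y=O(s^3)$ because $M_{\la_0}(\zeta^0)$ is injective on $V$. Multiplying \eqref{Fm} by $e$ gives
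\[
\hat b\,(\la-\La(\zeta))=\frac\la4s^2\sum_je_j^4+O(s^3).
\]
Equation \eqref{Fz} gives $s^2\nabla_\zeta\rho=O(s^4)$, so $\nabla\La(\zeta)=O(s^2)$ by \eqref{grho}. Then \eqref{Loj} yields $\La(\zeta)-\la_0=O(s^{2/\theta})=o(s^2)$. All the assertions follow.
\end{proof}

Now fix $\la_0>0$ and let $\la=\la_0+\delta$ with $\delta>0$ small. We use the coordinates
\[
m=\delta^{1/2}\sigma\,e_\la(\zeta)+\delta^{3/2}\eta,\qquad(\zeta,\sigma,\eta)\in\mathcal N_\delta:=S_\delta\times[\sigma_-,\sigma_+]\times\mathcal B,
\]
where $\mathcal B=\{\eta\in V:|\eta|\le L\}$. We write $\tilde F$ for $F$ in these coordinates.

\begin{lemma}\label{suf}
The constants $0<\sigma_-<\sigma_+$ and $L$ can be chosen so that the following holds for small $\delta$.

\noindent{\rm(i)} The critical points of Lemma \ref{nec} lie in the interior of $\mathcal N_{\la_n-\la_0}$ for large $n$.

\noindent{\rm(ii)} If $K$ is essential, $\tilde F$ has a critical point in $\mathcal N_\delta$ with $\zeta\in P_\delta$. As $\delta\to0$, $\dist(\zeta,K)\to0$.

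\noindent{\rm(iii)} $\deg(\nabla\tilde F,\mathcal N_\delta,0)=(-1)^{k+1}\big[\chi(\{\La\le\la_0+\frac\delta2\})-\chi(\{\La\le\la_0-\frac\delta2\})\big]$.
\end{lemma}

\begin{proof}
On $S_\delta$ the ratio $\rho/\delta$ lies between positive constants, and $\eta\cdot M\eta\ge c|\eta|^2$ for $\eta\in V$. For bounded $\eta$, and $\sigma$ in a compact subset of $(0,\infty)$, we have $|Mm|=O(\delta^{3/2})$ and $\ve=O(\delta^2)$. Hence \eqref{Fm}--\eqref{grho} give
\begin{align*}
\pp_\sigma\tilde F&=\alpha^2\delta^2\Big[\frac\rho\delta\sigma-\frac\la4\sigma^3\sum_je_j^4+O(\delta^{1/2})\Big],\\
\eta\cdot\nabla_\eta\tilde F&=\alpha^2\delta^3\Big[\eta\cdot M\eta+\eta\cdot\Big(\frac\rho\delta\sigma e-\frac\la4\sigma^3e^3\Big)+O(\delta^{1/2})\Big],\\
\nabla_\zeta\tilde F&=-\frac{\alpha^2}2\delta\sigma^2\hat b\,\big[\nabla\La+O(\delta)\big].
\end{align*}
Choose $\sigma_\pm$ so that the leading term of the first line is strictly positive for $\sigma\le\sigma_-$ and strictly negative for $\sigma\ge\sigma_+$, uniformly on $S_\delta$. Then choose $L$ so that the leading term of the second line is at least $1$ for $|\eta|\ge L$ and $\sigma\le\sigma_+$. With Lemma \ref{nec}, this proves (i).

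The third line shows that $\nabla\La\cdot\nabla_\zeta\tilde F<0$ wherever $|\nabla\La|\ge C_1\delta$, for some constant $C_1$. By \eqref{Loj}, $|\nabla\La|\ge c\delta^\theta\gg\delta$ on $\pp S_\delta$. Fix $\sigma_0\in(\sigma_-,\sigma_+)$. On each face of $\mathcal N_\delta$, the corresponding component of $\nabla\tilde F$ has positive scalar product with that of the field
\[
(-\nabla\La,\ \sigma_0-\sigma,\ \eta).
\]
So the two fields have the same degree, namely $(-1)^{3k+1}\deg(\nabla\La,S_\delta,0)$. The Poincar\'e--Hopf theorem on the two sublevel sets gives (iii).

To prove (ii), suppose that $\tilde F$ has no critical point in $\mathcal N=P_\delta\times[\sigma_-,\sigma_+]\times\mathcal B$. The boundary of $P_\delta$ consists of points of $\pp S_\delta$ and of gradient lines through the relative boundary of $K'$. On it, $|\nabla\La|\gg\delta$. Define
\[
X=\vartheta_1(-\nabla\La,0,0)+\vartheta_2(0,\sigma_0-\sigma,0)+\vartheta_3(0,0,\eta)+\vartheta_0\nabla\tilde F .
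\]
Here $\vartheta_1,\vartheta_2,\vartheta_3\ge0$ are cut-offs, equal to $1$ near the corresponding faces and supported where the corresponding field strictly increases $\tilde F$. The cut-off $\vartheta_0\ge0$ is supported in the interior of $\mathcal N$ and is positive where the other three vanish.

Then $X\cdot\nabla\tilde F>0$ on $\mathcal N$, so every orbit of $X$ leaves $\mathcal N$. Near $\pp P_\delta$ the component $\zeta$ follows $-\nabla\La$, which preserves $\Pi(\zeta)$. Orbits therefore leave exactly through the closed set
\[
\mathcal N^-=\{\zeta\in P_\delta^-\}\cup\{|\eta|=L\}.
\]
By Wa\.zewski's principle \cite{C}, $\mathcal N^-$ is a strong deformation retract of $\mathcal N$. But by the K\"unneth formula, $H_j(\mathcal N,\mathcal N^-)\cong H_{j-k+1}(P_\delta,P_\delta^-)$, and this is nonzero for some $j$. This contradiction gives a critical point. There $|\nabla\La(\zeta)|\le C_1\delta$, so $\zeta$ approaches $K$.
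\end{proof}

\section{The linear problem}

Let $T$ be the span of the $4k$ functions $Z_a$. We use the following standard fact; see \cite{R}. In $D^{1,2}(\R^3)$, the first eigenvalues of $-\Delta v=\nu w_{0,1}^4v$ are $1$, $5$ and $35/3$. The first eigenspace is spanned by $w_{0,1}$, and the second by the four derivatives of $w_{\zeta,\mu}$ with respect to its parameters.

\begin{lemma}\label{lin}
For small $|m|$, the compression of $E''(U)$ to $T^\perp$ has a uniformly bounded inverse and Morse index $k$.
\end{lemma}

\begin{proof}
By rescaling, the Gram matrix of the $U_i$ and $Z_a$ tends to a positive diagonal matrix as $m\to0$. Since $U^4U_i-f_i\to0$ in $L^{6/5}$, we have $E''(U)U_i=-4U_i+o(1)$. It therefore suffices to show that $\langle E''(U)v,v\rangle\ge\frac12$ for unit vectors $v$ orthogonal to all $U_i$ and $Z_a$.

Take such vectors along a sequence with $m\to0$. Along a subsequence, $\mu_i^{1/2}v(\zeta_i+\mu_iy)$ converges weakly to some $v^i\in D^{1,2}(\R^3)$, and $\sum_i\int|\nabla v^i|^2\le1$. Each $v^i$ is orthogonal to the first two eigenspaces. Since $U^4-\sum w_i^4\to0$ in $L^{3/2}$,
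\[
5\int_\Omega U^4v^2\longrightarrow5\sum_i\int_{\R^3}w_{0,1}^4(v^i)^2\le\frac37 .\qedhere
\]
\end{proof}

\section{The nonlinear problem}

\begin{prop}\label{red}
There is $c_0>0$ such that, for each admissible $p$, there is a unique $\phi=\phi(p)\in T^\perp$ with $\|\phi\|\le c_0$ and $E'(U+\phi)\in T$. It is of class $C^2$ in $p$, and $\|\phi\|\le C\ve$. Let $F(p)=E(U+\phi)$.

\noindent{\rm(i)} $F$ satisfies \eqref{Fm} and \eqref{Fz}. The function $U+\phi$ solves \eqref{P} if and only if $\nabla F(p)=0$, and in that case $U+\phi=\sum w_i+O(|m|)$ uniformly in $\Omega$.

\noindent{\rm(ii)} Let $u_n$ be solutions with $\|u_n-U(p_n)\|\to0$, where $p_n$ is admissible and $m_n\to0$. Then $u_n=U(p_n')+\phi(p_n')$ for large $n$, with $\mu_i'/\mu_i\to1$ and $\zeta_i'-\zeta_i=o(\mu_i)$. The parameter $p_n'$ is unique up to permutation.
\end{prop}

\begin{proof}
The map $E''$ is Lipschitz on bounded sets. So the existence, uniqueness, bound and regularity of $\phi$ follow from Lemmas \ref{exp} and \ref{lin}, by the contraction principle and the implicit function theorem.

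Write $E'(U+\phi)=\sum c_aZ_a$, where $c_a=O(\ve)$. Differentiating $\langle Z_{a'},\phi\rangle=0$ gives
\begin{equation}\label{DF}
D_aF=\sum_{a'}c_{a'}\big(\langle Z_{a'},Z_a\rangle-\langle D_aZ_{a'},\phi\rangle\big).
\end{equation}
The matrix in parentheses is invertible, so $\nabla F=0$ exactly when all $c_a$ vanish. Also
\[
D_aF=\langle E'(U+\phi),Z_a\rangle+O(\ve^2)=\langle E'(U),Z_a\rangle+O\big(\ve\|E''(U)Z_a\|+\ve^2\big).
\]
Lemma \ref{exp} now gives \eqref{Fm} and \eqref{Fz}.

At a critical point $|Mm|=O(|m|^3)$. Hence $\|\phi\|\le C\mu^2$, and $|\mathcal E|\le C\mu^{-1/2}$ by \eqref{psib}. For any $x\in\bar\Omega$, rescale by $\hat v(y)=\mu^{1/2}v(x+\mu y)$. Then $\hat U$ is bounded and $\|\hat\phi\|_{L^6}\le C\mu^2$. So the potential $(\hat U+\hat\phi)^4$ is small in $L^{3/2}$ on balls of a small fixed radius, and Moser iteration bounds $\hat U+\hat\phi$. Thus $\hat\phi$ solves a linear Neumann problem with bounded coefficients and right-hand side $O(\mu^2)$. It follows that $|\hat\phi|\le C\mu^2$, that is, $|\phi|\le C\mu^{3/2}$. This completes (i).

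For (ii), use the variables $\log\mu_i'$ and $\zeta_i'/\mu_i$. In them, the map
\[
p'\mapsto\big(\langle u_n-U(p'),Z_a(p')\rangle\big)_a
\]
is $o(1)$ at $p_n$. Near $p_n$ its derivative is close to minus the Gram matrix. So it has a unique zero $p_n'$ near $p_n$, and $u_n-U(p_n')=\phi(p_n')$ by the uniqueness of $\phi$. Two sums of bubbles that are close in $H^1$ have parameters that are close in these variables, up to permutation. This gives the last assertion.
\end{proof}

\section{Blow-up analysis}

We adapt the method of isolated blow-up points \cite{LZ,Z,DL}. The new point is the estimate \eqref{bdry}, which requires neither convexity nor an energy bound.

\begin{prop}\label{blow}
Let $u_n$ solve \eqref{P} for $\la_n\to\la_0\in[0,\infty)$, with $\max u_n\to\infty$. Assume that $u_n$ is uniformly bounded on $\{x\in\pp\Omega:\HH(x)<0\}$. Then $\la_0>0$. Along a subsequence there are points $\zeta_{1,n},\dots,\zeta_{k,n}$ with distinct limits, and mutually comparable numbers $\mu_{i,n}\to0$, such that
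\[
u_n\le C\sum_iw_{\zeta_{i,n},\mu_{i,n}},\qquad\mu_{i,n}^{1/2}u_n(\zeta_{i,n}+\mu_{i,n}y)\to w_{0,1}(y)\ \text{ locally uniformly}.
\]
For each $i$, either $\zeta_{i,n}$ converges to an interior point, or $\zeta_{i,n}\in\pp\Omega$ and $\HH(\zeta_{i,n})\to0$.
\end{prop}

We pass to subsequences freely. Harnack's inequality and elliptic estimates hold up to the boundary, by even reflection. If rescalings $t_n^{1/2}u_n(x_n+t_ny)$ with $t_n\to0$ are locally bounded, they converge in $C^2_{\rm loc}$ on $\R^3$ or on a half-space. In the second case we extend limits evenly. By \cite{CGS}, the limit is $0$ or a bubble.

Write $\Omega_t=\Omega\cap B_t(x_n)$. If $|x-x_n|u_n^2\le C$ in $\Omega_{2t}$, then
\begin{equation}\label{centre}
\sup_{\Omega_t}u_n\le C'\big(u_n(x_n)+t^{-1/2}\big).
\end{equation}
Indeed, if the maximum $a$ has $a^2t$ large, it is attained within distance $Ca^{-2}$ of $x_n$, and Harnack's inequality applies at that scale. Under the same hypothesis, Harnack's inequality holds on annuli about $x_n$, with constants depending on the ratio of the radii. Fix a small $\ell_0=\ell_0(\Omega)>0$.

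\begin{lemma}\label{loc}
In the setting of Proposition \ref{blow}, let $x_n$ be critical points of $u_n$ and let $\ell_n\le\ell_0$. Suppose that either $x_n\in\pp\Omega$ or $B_{\ell_n}(x_n)\subset\Omega$, and that
\[
|x-x_n|u_n^2\le C\ \text{ in }\Omega_{\ell_n/2},\qquad\ell_nu_n(x_n)^2\to\infty .
\]
Put $\mu_n=\sqrt3\,u_n(x_n)^{-2}$ and $w_n=w_{x_n,\mu_n}$.

\noindent{\rm(a)} $\mu_n^{1/2}u_n(x_n+\mu_ny)\to w_{0,1}$, and $u_n\le Cw_n$ in $\Omega_{\ell_n/4}$.

\noindent{\rm(b)} If $\ell_n\to0$, then $\ell_n\mu_n^{-1/2}u_n(x_n+\ell_ny)\to3^{1/4}|y|^{-1}+h(y)$ for small $y\neq0$, where $h$ is harmonic near $0$ and $h(0)\le0$.

\noindent{\rm(c)} If $\ell_n\ge c>0$ and $x_n\in\pp\Omega$, then $\HH(x_n)\to0$.
\end{lemma}

\begin{proof}
The convergence in (a) follows from \eqref{centre} and $\nabla u_n(x_n)=0$. If $x_n\in\pp\Omega$, then $\HH(x_n)\ge0$ for large $n$, because $u_n(x_n)\to\infty$. We take $x_n=0$ and omit $n$.

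\emph{Step 1.} Suppose that $\mu\ll t\le\ell/8$ and $u\le Cw$ in $\Omega_{2t}$. Multiply the equation by $x\cdot\nabla u+u/2$ and integrate over $\Omega_t$. Since $x\cdot\nu=O(|x|^2)$ on $\pp\Omega\cap B_t$, we get
\begin{multline}\label{poh}
\int_{\Omega\cap\pp B_t}\Big[\frac t2|\nabla u|^2-t(\pp_ru)^2-\frac u2\pp_ru\Big]\\
+\frac12\int_{\pp\Omega\cap B_t}(x\cdot\nu)|\nabla u|^2=O\Big(\mu+\frac{\mu^3}{t^3}\Big).
\end{multline}
The second integral is absent in the interior case. In the boundary case we claim that, for some $a$ comparable to $\mu^{1/2}$,
\begin{equation}\label{bdry}
\int_{\pp\Omega\cap B_t}(x\cdot\nu)|\nabla u|^2=\pi a^2\HH(0)\log\frac t\mu+O(\mu).
\end{equation}

To see this, use coordinates $z=(z',z_3)$. Here $z_3$ is the distance to $\pp\Omega$, and $z'$ is the projection of the nearest boundary point onto the tangent plane at $0$. The even extension of $u$ in $z_3$ is $C^2$. Elliptic estimates give $|\nabla^ju|\le C\mu^{1/2}(\mu+|z|)^{-1-j}$ for $j\le2$ and $|z|\le3t/2$. The metric is Euclidean up to $O(|z|)$, so
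\[
-\Delta_zu=u^5+O(\mu^{1/2}|z|^{-2}).
\]
Subtract from $u$ the Newtonian potential of the right-hand side over $\{|z|<3t/2\}$. What remains is harmonic and bounded by $C\mu^{1/2}/t$. With $a=\frac1{4\pi}\int_{|z|<3t/2}u^5\,dz$, it follows that for $\mu\le|z|\le t$
\[
\nabla_zu=-a\frac z{|z|^3}+O\Big(\mu^{1/2}\Big[\frac\mu{|z|^3}+\frac1{|z|}+\frac1{t^2}\Big]\Big).
\]
Thus $|\nabla u|^2=a^2|z|^{-4}\big(1+O(\mu/|z|+|z|+|z|^2/t^2)\big)$. On $\pp\Omega$ we have $x\cdot\nu=\frac12\mathrm{II}(z',z')+O(|z'|^3)$, and the integral of $\frac12\mathrm{II}$ over the unit circle is $\pi\HH(0)$. The relative errors have bounded integral against $dr/r$ on $(\mu,t)$. The region $|z|\le\mu$ contributes $O(\mu)$. This proves \eqref{bdry}.

If $t\ge c$, the first integral in \eqref{poh} is $O(\mu)$. In the boundary case, \eqref{bdry} then gives $\HH(x_n)\to0$.

If $t\to0$, consider $v=t\mu^{-1/2}u(ty)\le C/|y|$. It solves
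\[
-\Delta v+\la t^2v=(\mu/t)^2v^5 .
\]
By dominated convergence, the right-hand side tends to $\alpha\delta_0$, after reflection in the boundary case. So $v\to3^{1/4}|y|^{-1}+h$ in $0<|y|<2$, with $h$ harmonic. Multiplied by $t/\mu$, the first integral in \eqref{poh} tends to $2\pi3^{1/4}h(0)$, or to half of this in the boundary case. The second integral is at least $-C\mu$. Hence $h(0)\le0$.

\emph{Step 2.} Let $t_n$ be the largest $t\le\ell_n/8$ such that $u_n\le2w_n$ in $\Omega_t$. Then $t_n/\mu_n\to\infty$. Suppose that $t_n/\ell_n\to0$. By Harnack's inequality, $u_n\le C_Lw_n$ in $\Omega_{Lt_n}$ for every fixed $L$. So the limit in Step 1 is positive and harmonic in $\R^3\setminus\{0\}$, and $h$ is a nonnegative constant. Step 1 gives $h=0$. But $u_n=2w_n$ somewhere on $\pp B_{t_n}$, which gives $h=3^{1/4}$. This is a contradiction.

Hence $t_n\ge c\ell_n$, and Harnack's inequality gives (a). Step 1 with $t=\ell_n/8$ now gives (b) and (c).
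\end{proof}

\begin{proof}[Proof of Proposition \ref{blow}]
Let $\mathcal K_n$ be the set of critical points of $u_n$ that lie on $\pp\Omega$ or satisfy $\dist(x,\pp\Omega)u_n(x)^2\ge1$. It is compact. By the Neumann condition it contains all local maxima of $u_n|_{\pp\Omega}$.

Choose points $x^1,x^2,\dots\in\mathcal K_n$ successively, with $x^j$ maximizing $u_n$ among those $x\in\mathcal K_n$ for which $|x-x^i|u_n(x)^2\ge1$ for all $i<j$. This ends with a finite set $A_n$ such that
\[
|x-x'|u_n(x)^2\ge1\ \ (x\ne x'\in A_n),\qquad\dist(x,A_n)u_n(x)^2<1\ \ (x\in\mathcal K_n).
\]
We claim that
\begin{equation}\label{weak}
\dist(x,A_n)\,u_n(x)^2\le C\quad\text{in }\bar\Omega .
\end{equation}
Otherwise, rescale by $u_n(y_n)^{-2}$ about a maximum point $y_n$ of the left-hand side. The rescalings are locally bounded and converge to a bubble. Near its centre, $u_n$ has a local maximum in the whole-space case, and $u_n|_{\pp\Omega}$ has one in the half-space case. This point belongs to $\mathcal K_n$, and there the left-hand side of \eqref{weak} tends to infinity. That is impossible.

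For $x\in A_n$ let $\ell(x)$ be the least of $\ell_0$, $\dist(x,A_n\setminus\{x\})$ and, if $x\notin\pp\Omega$, $\dist(x,\pp\Omega)$. Let $\ell_n=\ell(x_n)$ be the minimum over $A_n$. We show that $\ell_n\ge c>0$.

Suppose that $\ell_n\to0$, and put $\tilde u_n(y)=\ell_n^{1/2}u_n(x_n+\ell_ny)$. The rescaled sets $A_n$ converge locally to a discrete set. Add its mirror image if the limit domain is a half-space, and call the result $A$. It contains $0$ and at least one other point $y_1$. By \eqref{weak}, $\tilde u_n$ is locally bounded off $A$. By construction, $\tilde u_n$ is bounded below along each convergent sequence of rescaled points of $A_n$.

If $\tilde u_n$ is bounded along all these sequences, it is locally bounded by \eqref{centre}. Its limit is then a bubble with two critical points, which is absurd. So $\tilde u_n\to\infty$ along one of them. By Lemma \ref{loc}(a) and Harnack's inequality, $\tilde u_n\to0$ off $A$. Then $\tilde u_n\to\infty$ along all of them. Otherwise \eqref{centre} and Harnack's inequality would contradict the lower bound.

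Apply Lemma \ref{loc}(b) at each of these points. By Harnack's inequality the corresponding scales are comparable. Hence $\ell_n\mu_n^{-1/2}u_n(x_n+\ell_ny)$ converges to a positive harmonic function in $\R^3\setminus A$ with a pole at each point of $A$. By the maximum principle this function is at least $3^{1/4}|y|^{-1}+c|y-y_1|^{-1}$ for some $c>0$. So $h(0)>0$, contradicting Lemma \ref{loc}(b).

Thus $\ell_n\ge c$, and $A_n$ has bounded cardinality. Let $\zeta_{i,n}$ be those points of $A_n$ at which $u_n\to\infty$. By \eqref{centre} and \eqref{weak}, there is at least one, and $u_n$ is bounded away from them. Lemma \ref{loc} applies at each $\zeta_{i,n}$.

Green's representation and $G_{\la_n}\ge G_{\la_0+1}\ge c$ give $u_n\ge c\mu_{j,n}^{1/2}$ in $\Omega$ for every $j$. With Lemma \ref{loc}(a), this shows that the $\mu_{i,n}$ are comparable. Harnack's inequality then gives the global upper bound. Finally,
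\[
c\mu_{1,n}^{1/2}\le\int_\Omega u_n^5=\la_n\int_\Omega u_n\le C\la_n\mu_{1,n}^{1/2},
\]
so $\la_0>0$.
\end{proof}

\section{Final argument}

\begin{proof}[Proof of Theorem \ref{t4}{\rm(a)} and {\rm(b)}]
In case (a), Proposition \ref{blow} applies, and all its limit points are interior. It provides admissible parameters $p_n$. By dominated convergence after rescaling, $u_n^5-\sum f_i\to0$ in $L^{6/5}$, so $\|u_n-U(p_n)\|\to0$. By Proposition \ref{red}, $u_n=U(p_n')+\phi(p_n')$ with $\nabla F(p_n')=0$. Lemma \ref{nec} and Proposition \ref{red}(i) give (a).

For (b), apply Lemma \ref{suf}(ii) to the function $F$ of Proposition \ref{red}. The resulting solutions have the form \eqref{form} by Proposition \ref{red}(i) and Lemma \ref{nec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Since $\HH>0$, Proposition \ref{blow} shows that every blowing-up sequence with bounded $\la_n$ is bounded on $\pp\Omega$. By Theorem \ref{t4}(a), $\la_n$ then tends to a point of $\Sigma$ strictly from above. This gives the a priori bounds. Also $\max u\ge\la^{1/4}$, because $\int u^5=\la\int u$. So $d(\la)$ is defined for all $\la$, and is constant on $[a,b]$ if $[a,b)\cap\Sigma=\emptyset$.

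For small $\la$ the constant is the only solution, by the first part of \S10. Its linearization $-\Delta-4\la$ is nondegenerate with Morse index $1$. Hence $d(\la)=-1$ for $\la\le\la_1^*$.

Let $\la_0\in\Sigma$. Take a ball in $C^1(\bar\Omega)$ whose interior contains all solutions for $\la=\la_0$. For small $\delta>0$, the jump $d(\la_0+\delta)-d(\la_0)$ is the degree of the set $\mathcal Z_\delta$ of solutions outside this ball. These solutions blow up as $\delta\to0$. By Theorem \ref{t4}(a), their parameters approach the compact sets $\{\La=\la_0\}$, with $m/|m|-e\to0$. We can therefore use one fixed reduction for each of the finitely many relevant $k$. By Proposition \ref{red}(ii) and Lemma \ref{suf}(i), $\mathcal Z_\delta$ consists exactly of the functions $U+\phi$ given by critical points of $\tilde F$ in the sets $\mathcal N_\delta$. Each solution corresponds to $k!$ critical points.

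Fix $\delta$. By the Sard--Smale theorem, the map $E'$ on $C^1(\bar\Omega)$ has arbitrarily small regular values $h$. The degree of $\mathcal Z_\delta$ is the sum of $(-1)^{\text{Morse index}}$ over the critical points of $E-\langle h,\cdot\rangle$ near $\mathcal Z_\delta$. By elliptic regularity, nearness in $H^1$ and in $C^1$ are equivalent for these points.

The reduction persists for this functional, and the reduced function $\tilde F_h$ tends to $\tilde F$ in $C^1(\mathcal N_\delta)$ as $h\to0$. The Hessian of $\tilde F_h$ is the Schur complement of the Hessian on $T^\perp$. By Lemma \ref{lin}, each Morse index is thus $k$ plus the corresponding index of $\tilde F_h$. Lemma \ref{suf}(iii) gives
\begin{align*}
d(\la_0+\delta)-d(\la_0)&=\sum_k\frac{(-1)^k}{k!}\deg(\nabla\tilde F,\mathcal N_\delta,0)\\
&=-\sum_k\frac1{k!}\Big[\chi(\{\La\le\la_0+\tfrac\delta2\})-\chi(\{\La\le\la_0-\tfrac\delta2\})\Big].
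\end{align*}
Now sum the jumps. The set where $M_\la$ is positive definite is $\{\La<\la\}$, which is homotopy equivalent to $\{\La\le\la'\}$ for $\la'$ slightly below $\la$.
\end{proof}

\section{Generic and exceptional domains}

Deform $\Omega$ to $(\mathrm{id}+tX)\Omega$, where $X$ vanishes near the points $\zeta_i$. After pulling back to $\Omega$, the Green function depends smoothly on $t$. Differentiating the minimum in Lemma \ref{var} gives Hadamard's formula
\begin{equation}\label{had}
\frac d{dt}\Big|_{t=0}m\cdot M_\la m=\int_{\pp\Omega}(X\cdot\nu)\big(|\nabla\mathcal G_m|^2+\la\mathcal G_m^2\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t4}{\rm(c)}]
Fix $k$ and $t_0$, and consider the property that all critical points with $\La\le t_0$ are nondegenerate. It is open in the domain. Indeed, the compactness in Lemma \ref{Lam} is uniform under small perturbations, and $\La$ varies continuously in $C^2_{\rm loc}$. By Baire's theorem it suffices to prove density.

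Let $v=b^{-1/2}\mathcal G_e$, evaluated at $(\La(\zeta),\zeta)$. By \eqref{had}, the first variation of $\La$ is
\[
\dot\La(\zeta)=-\int_{\pp\Omega}(X\cdot\nu)(|\nabla v|^2+\La v^2).
\]
We claim that at a critical point the map $X\mapsto\nabla\dot\La(\zeta)$ is onto $\R^{3k}$. If not, there is a direction $\xi\ne0$ such that the derivative $v'$ of $v$ with respect to $\zeta$ in the direction $\xi$ satisfies
\[
\nabla v\cdot\nabla v'+\La vv'=0\quad\text{on }\pp\Omega .
\]
Since $\nabla\La(\zeta)=0$, we have $\Delta v'=\La v'$ away from the $\zeta_i$, and $\pp_\nu v'=0$. At the maximum and the minimum of $v'|_{\pp\Omega}$ we thus have $\nabla v'=0$. Since $v>0$, it follows that $v'=0$ there. So $v'$ has zero Cauchy data on $\pp\Omega$, and $v'\equiv0$ by unique continuation. But $v'$ has a dipole singularity at each $\zeta_i$ with $\xi_i\neq0$. This proves the claim.

By compactness, finitely many fields $X_j$ supported near $\pp\Omega$ give surjectivity at all critical points with $\La\le t_0$. For the domains $(\mathrm{id}+\sum s_jX_j)\Omega$ with $s$ small, the map $(s,\zeta)\mapsto\nabla\La$ is then a submersion at its zeros with $\La\le t_0$. The parametric Sard theorem gives density. The last assertion of (c) follows from (a) and (b).
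\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}{\rm(d)}]
We take $k=1$ and write $x=(x',x_3)$. We first construct a domain symmetric about the $x_3$-axis, and numbers $\la_0,t>0$, such that
\begin{equation}\label{jet}
\Psi:=\big(g_\la,\ \pp_3g_\la,\ \pp_3^2g_\la,\ \pp_3^3g_\la,\ \pp_3\pp_\la g_\la\big)(0)=(0,0,0,t,t)\quad\text{at }\la=\la_0 .
\end{equation}

Start with the cylinder $\{|x'|<1\}$. By \eqref{super} and \eqref{gup}, $g_\la(0)$ vanishes at some $\bar\la>0$, and $\pp_\la g_\la(0)>0$. The other four entries of $\Psi$ vanish for all $\la$. Perturb the cylinder to
\[
\Big\{|x'|<1+\sum_{j=1}^4s_jV_j(x_3)\Big\},\qquad V_j\in C_c^\infty(\R).
\]
By \eqref{had}, at $s=0$,
\[
\pp_{s_j}g_\la(0,0,z)=2\pi\int_\R V_j(y)\,\kappa_\la(y-z)\,dy .
\]
Here $\kappa_\la(y)$ is the value of $|\nabla G_\la(\cdot,0)|^2+\la G_\la(\cdot,0)^2$ at a boundary point of height $y$. Separation of variables gives $\kappa_\la(y)=(2\pi^2)^{-1}\exp(-2\sqrt\la|y|)$ as $|y|\to\infty$, up to terms that decay exponentially faster together with their derivatives.

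The functions $\kappa',\kappa'',\kappa''',\pp_\la\kappa'$ are linearly independent. Indeed, only the last has an extra factor $|y|$ at infinity, and the first three are independent by Fourier transform. So we can choose the $V_j$ to make $(\la,s)\mapsto\Psi$ a local diffeomorphism at $(\bar\la,0)$.

Now close the perturbed cylinders by smooth axisymmetric caps beyond $|x_3|=L$. Their Green functions decay exponentially in $x_3$. So a cut-off argument and the resolvent identity show that the maps $\Psi$ of the capped domains converge to that of the uncapped ones as $L\to\infty$, uniformly near $(\bar\la,0)$. By Brouwer degree, \eqref{jet} holds for some small $t>0$ in one of these bounded domains. By symmetry, $0$ is a critical point of $\La$ there, at level $\la_0$.

By \eqref{super} with $D=\R^3$ and $D_1=\Omega$, the kernel $R_\la$ is positive semidefinite. Hence $\pp_{x_l}\pp_{y_l}R_\la\ge0$ on the diagonal, and
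\[
\Delta g_{\la_0}(0)\le-2\la_0R_{\la_0}(0,0)=-\frac{\la_0^{3/2}}{2\pi}<0 .
\]
By \eqref{jet} and symmetry, $D^2_{x'}g_{\la_0}(0)$ is then a negative multiple of the identity.

Suppose that $0$ is a bubbling configuration, and put $\delta_n=\la_n-\la_0>0$. By \eqref{Fz} and Lemma \ref{nec}, there are points $(x_n',z_n)\to0$ at which $\nabla g_{\la_n}=O(\delta_n^{3/2})$. Since $\nabla_{x'}g_\la=0$ on the axis, $x_n'=O(\delta_n^{3/2})$. Therefore $\pp_3g_{\la_n}(0,z_n)=O(\delta_n^{3/2})$. But \eqref{jet} gives
\[
\pp_3g_{\la_n}(0,z_n)=\big(\tfrac t2+o(1)\big)z_n^2+(t+o(1))\delta_n\ge\tfrac t2\delta_n ,
\]
a contradiction.
\end{proof}

\section{The Lin--Ni conjecture}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose first that $\HH\ge0$, and let $u_n$ be solutions with $\la_n\to0$. By Proposition \ref{blow} they are uniformly bounded. Since $\int u_n^5=\la_n\int u_n\to0$, elliptic estimates give $u_n\to0$ uniformly. With $\bar u_n$ the mean of $u_n$,
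\[
\int_\Omega|\nabla u_n|^2\le\int_\Omega(u_n^5-\bar u_n^5)(u_n-\bar u_n)\le5\max u_n^4\int_\Omega(u_n-\bar u_n)^2 .
\]
By Poincar\'e's inequality, $u_n$ is constant for large $n$.

Now suppose that $\HH<0$ somewhere. For small $\la$, $\zeta\in\pp\Omega$ and $0<\mu\le\la^8$, put
\[
w=w_{\zeta,\mu},\qquad\gamma=\frac1{\la|\Omega|}\int_\Omega w^5,\qquad U=w+\gamma .
\]
The number $\gamma$ is comparable to $\mu^{1/2}/\la$. All constants below are independent of $\la$, $\mu$ and $\zeta$. Write $v=\bar v+v_0$, where $\bar v$ is the mean. Then $|\bar v|\le C\la^{-1/2}\|v\|$ and $\|v_0\|_{H^1}\le C\|v\|$.

Since $\int_{\pp\Omega}\pp_\nu w=-\la\gamma|\Omega|$, we have
\[
\langle E'(U),v\rangle=\int_{\pp\Omega}v_0\,\pp_\nu w+\la\int_\Omega wv-\int_\Omega(U^5-w^5)v .
\]
On $\pp\Omega$ we have $|\pp_\nu w|\le C\mu^{1/2}/|x-\zeta|$, so $\|\pp_\nu w\|_{L^{4/3}(\pp\Omega)}\le C\mu^{1/2}$. Also $\|w\|_{L^2}\le C\mu^{1/2}$ and $\|U^5-w^5\|_{L^{6/5}}\le C\mu/\la$. The trace and Sobolev inequalities give
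\[
\|E'(U)\|\le C\mu^{1/2}.
\]

Let $D_a$ be $\mu\pp_\mu$, or $\mu$ times one of the two tangential derivatives in $\zeta$. Let $T$ be the span of the three functions $Z_a=D_aU$. The constant $\gamma$ and its $D_a$-derivatives of order at most two have norm $O(\mu^{1/2}\la^{-1/2})=o(1)$. So the Gram matrix of $U$ and the $Z_a$ is uniformly nondegenerate, and the $D_aZ_{a'}$ are bounded. Moreover
\[
\int_\Omega U^4\bar v^2\le C\frac{\mu+\gamma^4}\la\|v\|^2=o(\|v\|^2),\qquad E''(U)U=-4U+5E'(U).
\]
Hence $E''(U)$ is bounded, and the proof of Lemma \ref{lin} applies to the rescalings of $v_0$ on a half-space. Their limits, extended evenly, are orthogonal to the normal derivative of the bubble by parity. So the compression of $E''(U)$ to $T^\perp$ has a uniformly bounded inverse.

The Lipschitz constant of $E''$ on the unit ball about $U$ is $O(\la^{-3})$, and $\la^{-3}\mu^{1/2}\le\la$. The contraction argument of Proposition \ref{red} therefore gives $\phi\in T^\perp$ with $\|\phi\|\le C\mu^{1/2}$ and $E'(U+\phi)\in T$. The function $F(\mu,\zeta)=E(U+\phi)$ is $C^1$ and equals $E(U)+O(\mu)$. By \eqref{DF}, its critical points give solutions.

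Expanding in $\gamma$ and integrating by parts, we find
\[
E(U)=\frac13\int_\Omega w^6+\frac12\int_{\pp\Omega}w\,\pp_\nu w-\frac{\la|\Omega|\gamma^2}2+O(\mu).
\]
The first term is $E_0+O(\mu)$, where $E_0=\frac16\int_{\R^3}w_{0,1}^6$. In the second,
\[
w\,\pp_\nu w=-\frac{\sqrt3\,\mu\,(x-\zeta)\cdot\nu}{(\mu^2+|x-\zeta|^2)^2},
\]
which we integrate as in \eqref{bdry}. Thus
\[
F(\mu,\zeta)=E_0+\mu\Big[-\frac{\sqrt3\,\pi}2\HH(\zeta)\log\frac1\mu-\frac{\alpha^2+o(1)}{8\la|\Omega|}+O(1)\Big].
\]

Fix a small $\la$. At $\mu=\la^8$ we have $F<E_0$ for all $\zeta$. As $\mu\to0$, $F\to E_0$ uniformly in $\zeta$. If $\HH(\zeta)<0$, then $F>E_0$ for sufficiently small $\mu$. So $F$ attains its maximum at an interior point of $(0,\la^8)\times\pp\Omega$. This gives a solution with energy larger than $E_0$. It is not the constant, whose energy is $\la^{3/2}|\Omega|/3$.
\end{proof}

\end{document}
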